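\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\nm}[1]{[\![#1]\!]}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{A spectral dimension gap for subshifts of linear word complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of an eventually dendric subshift is carried by a set of packing dimension at most $1-c$, where $c>0$ depends only on the slope of its word complexity. This holds for every invariant measure, with no recurrence or Diophantine hypothesis. It applies to all Arnoux--Rauzy subshifts, all interval exchanges, and every direction on every translation surface. For an arbitrary subshift of linear complexity, we show that an absolutely continuous component forces cycles in the extension graphs at every scale.

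Both results come from an estimate for finite words: if a word of length $n$ on $d$ letters has no cycles in its extension graphs, then its exponential sums have $L^1$ norm $O(n^{1/2-c})$, with $c>0$ depending only on $d$.
\end{abstract}

\maketitle

\section{Introduction}

Low word complexity restricts the spectrum of a subshift. Creutz and Pavlov \cite{CP2} proved that an infinite minimal subshift with $\limsup p(n)/n<3/2$ has discrete spectrum, and at $3/2$ there is a weakly mixing example \cite{CP1}. Linear complexity of any slope excludes mixing \cite{Fe}. It does not exclude a Lebesgue component: the Rudin--Shapiro subshift has one \cite{Qu}, and its complexity is eventually $8n-8$ \cite{AS}.

In this paper we identify a combinatorial feature that every such example must have, namely cycles in its extension graphs at all scales. When these cycles are absent, the dimension of the spectrum is bounded away from one, however large the slope is. We give the background in Sections~\ref{i1} and~\ref{i2}, the results in Section~\ref{i3}, and their relation to earlier work in Section~\ref{i4}.

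\subsection{Word complexity and extension graphs}\label{i1}

The \textbf{word complexity} $p(n)$ of a subshift $X$ is the number of words of length $n$ in its language. The \textbf{extension graph} of a word $w$ is bipartite. It has a left vertex $a$ for each word $aw$, a right vertex $b$ for each word $wb$, and an edge from $a$ to $b$ for each word $awb$.

A subshift is \textbf{dendric} if all these graphs are trees \cite{B+}, and \textbf{eventually dendric} if all but finitely many are \cite{DP}. The second condition is equivalent to only finitely many of the graphs containing a cycle, and it implies that $p(n)/n$ converges to an integer. Examples include Sturmian subshifts, codings of interval exchanges, and Arnoux--Rauzy subshifts, some of which are weakly mixing \cite{CFM}. A finite word is \textbf{acyclic} if no extension graph in its set of factors contains a cycle.

\subsection{Spectral dimension}\label{i2}

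We say that a measure-preserving transformation or flow has \textbf{spectral dimension at most $\alpha$} if its maximal spectral type is carried by a countable union of sets of upper box dimension at most $\alpha$. Such a union has packing and Hausdorff dimension at most $\alpha$. Discrete spectrum has dimension zero, and an absolutely continuous component forces dimension one. A bound below one is much stronger than singularity, since singular measures can have full dimension.

\subsection{Main results}\label{i3}

\begin{maintheorem}\label{A}
For every $d\ge1$ there is $c_d>0$ with the following property. If $X$ is an eventually dendric subshift with $\lim p(n)/n<d$ and $\mu$ is any invariant probability measure, then $(X,\sigma,\mu)$ has spectral dimension at most $1-c_d$. So does every suspension flow over it with a locally constant roof.
\end{maintheorem}

\begin{maincorollary}\label{B}
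Every exchange of $d$ intervals, with or without flips, has spectral dimension at most $1-c_d$ for every invariant probability measure. On a compact translation surface of genus $g$, the flow in every direction has spectral dimension at most $1-c_{4g}$.
\end{maincorollary}

The Rudin--Shapiro subshift shows that linear complexity alone does not suffice for Theorem~\ref{A}. For general subshifts of linear complexity we prove the following.

\begin{maintheorem}\label{C}
For every $D$ there is $L$ with the following property. Let $X$ be a subshift with $\limsup p(n)/n<D$, and suppose that the spectrum of some invariant measure has an absolutely continuous component. Then for every large $n$ there is a word with length in $[n,Ln]$ whose extension graph contains a cycle.
\end{maintheorem}

Both theorems rest on an estimate for exponential sums, whose simplest form is the following. Throughout, $e(t)=\exp(2\pi it)$.

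\begin{maintheorem}\label{D}
For every $d$ there are $c,C>0$ such that every acyclic word $u_0\cdots u_{n-1}$ on $d$ letters, and every function $f$ on the letters with $|f|\le1$, satisfy
\[
\int_0^1\Big|\sum_{j<n}f(u_j)e(jt)\Big|\,dt\le Cn^{1/2-c}.
\]
\end{maintheorem}

Our constants come from compactness and are not effective. We also do not determine the least slope at which an absolutely continuous component can occur in a minimal subshift; the results quoted above place it in $[3/2,8]$.

\subsection{Interval exchanges and the spectral cocycle}\label{i4}

Katok \cite{Ka} proved that interval exchanges are never mixing. Veech \cite{Ve} proved that almost all are rigid, and so have singular spectrum. Berk \cite{Be} recently showed that every exchange of three intervals is spectrally disjoint from all mixing systems. These statements do not bound the dimension. Avila, Forni and Safaee \cite{AFS} give estimates in the opposite direction, namely H\"older continuity of spectral measures for typical exchanges not of rotation type.

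The matrices we use form the spectral cocycle of Bufetov and Solomyak \cite{BS1}, which is closely related to the Fourier matrix cocycle of \cite{BGM}. Its top Lyapunov exponent is at most half that of the incidence matrices, and strict inequality is a criterion for singularity. Strict inequality has been checked for particular families, including some self-similar interval exchanges \cite{BS2} and a class of two-letter substitutions \cite{RS}. Theorem~\ref{D} gives such a gap for every individual orbit, uniformly over all dendric systems on $d$ letters. No surface or invariant symplectic form is used.

\subsection{Square-root cancellation}

The Rudin--Shapiro sequence has exponential sums of size $O(\sqrt n)$ at all frequencies, and its correlations vanish. Dendric systems miss both properties by a power.

\begin{corollary}
If $|f|=1$ in Theorem~\ref{D}, then $\max_t|\sum_{j<n}f(u_j)e(jt)|\ge C^{-1}n^{1/2+c}$. In the setting of Theorem~\ref{A}, every nonzero $f\in L^2(\mu)$ and every $c<c_d$ satisfy
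\[
\sum_{|n|\le N}|\langle f\circ\sigma^n,f\rangle|^2\ge N^{c}\qquad\text{for all large }N.
\]
\end{corollary}

\begin{proof}
The first claim follows from $\|F\|_2^2\le\|F\|_1\|F\|_\infty$. For the second, let $\nu$ be the spectral measure of $f$, and cut the circle into $2N$ equal arcs $I$. Integrating the Fej\'er kernel against $\nu\times\nu$ bounds the sum below by a constant times $N\sum_I\nu(I)^2$. A fixed positive part of $\nu$ lies on $N^{1-c_d+o(1)}$ of the arcs, so the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Summary}

Section~\ref{defs} gives definitions. Section~\ref{sums} reduces the power saving to a qualitative estimate. In Section~\ref{limit} we show that if this estimate fails, then there is a stationary sequence of invertible substitutions whose cocycle grows at exactly the square-root rate. Section~\ref{type} proves a theorem of Hartogs type for band-limited functions on a torus. In Section~\ref{noflat} we use it to turn square-root growth into invariant subspaces that are analytic in both an expanding and a contracting direction. We then show that such subspaces have no volume growth, which gives a contradiction. Section~\ref{spec} deduces the spectral results.

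\section{Definitions}\label{defs}

Let $\A$ be a finite alphabet and $\sigma$ the left shift on $\A^{\Z}$. A \textbf{language} is a set of finite words closed under taking factors; it includes the empty word. We write $L(X)$ for the language of a subshift and $L(u)$ for the set of factors of a word. Complexity and extension graphs $E(w)$ are defined for any language. A language is \textbf{acyclic} if every $E(w)$ is a forest. Sublanguages inherit this property.

Let $\beta(w)$ be the number of letters that can follow $w$ minus one, or zero if there are none. The word $w$ is \textbf{right-special} if $\beta(w)>0$. Put $s(n)=\sum_{|w|=n}\beta(w)$. Then $p(n+1)-p(n)\le s(n)$, with equality for subshifts. If $E(w)$ is a forest, counting edges gives
\begin{equation}\label{forest}
\sum_{a}\beta(aw)\le\beta(w).
\end{equation}
For a subshift, equality holds exactly when the forest is a tree. Thus an acyclic language on $d$ letters has $s$ nonincreasing, $s\le d-1$, and $p(n)\le(d-1)n+1$.

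A \textbf{return word} to a nonempty word $w$ is a nonempty word $r$ such that $rw$ is in the language and contains $w$ exactly twice, as a prefix and as a suffix. Cut a word $u$ at the starting points of the occurrences of $w$, discard the two end pieces, and replace each return word by a letter. The result is the \textbf{derived word} of $u$ at $w$. Doing the same to the points of a minimal subshift $Z$ gives the \textbf{derived subshift} $Z_w$. We use the Return Theorem of \cite{B+}.

\begin{theorem}[\cite{B+}]\label{return}
In a minimal dendric subshift using every letter of $\A$, the return words to any word form a basis of the free group on $\A$.
\end{theorem}

For $\zeta\in\C^\A$ and $h\in\R^\A$, put $\zeta(u)=\prod_j\zeta_{u_j}$ and $h(u)=\sum_jh_{u_j}$. Write $\zeta e(th)$ for the vector $(\zeta_ae(th_a))_a$, and $\T$ for the unit circle. Define a row vector $P_u(\zeta)$ by
\[
P_u(\zeta)_b=\sum_{j:\,u_j=b}\zeta(u_0\cdots u_{j-1}).
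\]
For a substitution $\tau$, let $M_\tau(\zeta)$ be the matrix with rows $P_{\tau(a)}(\zeta)$. Put $(\zeta\circ\tau)_a=\zeta(\tau(a))$ and $|\tau|=\sum_a|\tau(a)|$. The \textbf{incidence matrix} of $\tau$ is $M_\tau(1,\dots,1)$. We have the chain rule
\begin{equation}\label{chain}
P_{\tau(v)}(\zeta)=P_v(\zeta\circ\tau)\,M_\tau(\zeta).
\end{equation}
The rule $P_{uv}=P_u+\zeta(u)P_v$ extends $P$ to the free group, where it is the abelianized Fox derivative, and \eqref{chain} still holds. So if $\tau$ is an automorphism of the free group, then $M_\tau^{-1}$ has Laurent polynomial entries and $\det M_\tau$ is a monomial up to sign.

Norms of vectors and matrices are Euclidean. We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also $y\lesssim x$.

\section{Exponential sums along acyclic words}\label{sums}

For a polynomial $F$ on $\T^\A$ and a word $u$, define
\[
\nm{F}=\sup_{\chi\in\T^\A,\ h\in[1,\infty)^\A}\int_0^1|F(\chi e(th))|^{1/2}\,dt,
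\qquad
\nm{u}=\sup_{\|f\|_\infty\le1}\nm{P_uf},
\]
where $f\in\C^\A$ is a column vector. The quantity $\nm F$ is subadditive. Let $E_d(n)$ be the maximum of $\nm u$ over acyclic words of length at most $n$ on at most $d$ letters. Our main estimate is the following.

\begin{proposition}\label{power}
For every $d$ there are $c\in(0,1/4)$ and $C$ with $E_d(n)\le Cn^{1/4-c}$.
\end{proposition}

Theorem~\ref{D} follows, because $\int|F|\le(\int|F|^{1/2})^{2/3}(\int|F|^2)^{1/3}$. In this section we deduce Proposition~\ref{power} from its qualitative form, which is proved in Sections~\ref{limit}--\ref{noflat}.

\begin{proposition}\label{qual}
For every $d$, $E_d(n)=o(n^{1/4})$.
\end{proposition}

\subsection{Derived words}

The next lemma adapts arguments of \cite{B+} to finite words.

\begin{lemma}\label{derived}
Let $L$ be a language in which $E(x)$ is a forest whenever $|x|\ge m$, and let $w\in L$ be nonempty with $|w|\ge m$. Then $w$ has at most $s(m)+1$ return words, and the derived word at $w$ of any $u\in L$ is acyclic.
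\end{lemma}

\begin{proof}
Take finitely many return words $r$. The words $rw$ are the leaves of a prefix tree rooted at $w$. Its internal vertices contain $w$ only as a prefix, so none is a proper suffix of another. By repeated use of \eqref{forest}, the sum of $\beta$ over these vertices is at most $s(m)$. Hence there are at most $s(m)+1$ leaves.

For a finite suffix code $U$, a finite prefix code $V$ and $|x|\ge m$, let $E_{U,V}(x)$ be the bipartite graph joining $y\in U$ to $z\in V$ when $yxz\in L$. We claim that it is a forest. It suffices to treat codes obtained from $\A$ by repeatedly replacing a word $z$ by $z\A$, or a word $y$ by $\A y$, since every finite code of the relevant kind is contained in one of these.

With $U=\A$, replacing $z$ replaces the star at $z$ by the forest $E(xz)$, whose left vertices are the neighbors of $z$. This creates no cycle. So all the graphs $E_{\A,V}(x)$ are forests. Replacing $y$ then replaces the star at $y$ by the forest $E_{\A,V}(yx)$, and the claim follows.

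The return words $r$ form a suffix code $U$, and the words $r'$ defined by $rw=wr'$ form a prefix code $V$. Let $\tau$ send each derived letter to its return word. The extension graph of a factor $y$ of the derived word is then a subgraph of $E_{U,V}(\tau(y)w)$.
\end{proof}

We also use a standard consequence of the Fine--Wilf theorem: a return word to $w$ of length at most $|w|/2$ is the prefix of $w$ whose length is the least period of $w$.

\subsection{A product estimate}

The next three lemmas apply to arbitrary words, and their constants are absolute.

\begin{lemma}\label{trivial}
We have $\nm u\lesssim|u|^{1/4}$. If $v$ is the derived word of $u$ at a factor $w$, then $\nm v\lesssim(|u|/|w|)^{1/4}$.
\end{lemma}

\begin{proof}
The numbers $h(u_0\cdots u_{j-1})$ are $1$-separated. A sum of $N$ exponentials with such frequencies and bounded coefficients has $L^2[0,1]$ norm $O(\sqrt N)$. This proves the first claim.

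All but at most $K=2|u|/|w|$ positions of $v$ carry one and the same letter $a$. Summing each run of $a$ as a geometric series gives $P_vf=F_1+F_2/(1-\zeta_a)$, where $F_1$ and $F_2$ are sums of $O(K)$ prefix monomials with bounded coefficients. Now use H\"older's inequality and $\int_0^1|1-\chi_ae(th_a)|^{-2/3}\,dt\lesssim1$.
\end{proof}

The Plancherel--P\'olya inequality (see \cite[Section 1.3]{Tr}) says that a Schwartz function $G$ with Fourier support in $[-2R,2R]$ satisfies
\[
\sum_{j\in\Z}\ \sup_{[j/R,(j+1)/R]}|G|^{1/2}\lesssim R\int_\R|G|^{1/2}.
\]
Let $F(t)=P_r(\chi e(th))f$, with $h\in[1,\infty)^\A$ and $R\ge h(r)\ge1$. Multiply $F$ by a fixed Schwartz function that has Fourier support in $[-1,1]$ and modulus at least one on $[0,2]$. Translation in $t$ only changes $\chi$, so we obtain
\begin{equation}\label{PP}
\sum_{0\le j<R}\ \sup_{[j/R,(j+1)/R]}|F|^{1/2}\lesssim R\,\nm{P_rf}.
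\end{equation}

Let $Q_{u,w}(\zeta)$ be the sum of $\zeta(u_0\cdots u_{j-1})$ over the positions $j$ at which $w$ occurs in $u$.

\begin{lemma}\label{product}
Let $v$ be the derived word of $u$ at $w$, and suppose that every return word to $w$ in $u$ begins with the nonempty word $r$. Then $\nm{Q_{u,w}\,P_rf}\lesssim(1+\nm v)\nm r$ whenever $\|f\|_\infty\le1$.
\end{lemma}

\begin{proof}
Let $\tau$ send the derived letters to the return words. Apart from its last term, $Q_{u,w}$ is a monomial times the sum of the coordinates of $P_v(\zeta\circ\tau)$. Put $R=h(r)$. Since $h(\tau(a))\ge R$ for every $a$, the average of $|Q_{u,w}(\chi e(th))|^{1/2}$ over any interval of length $1/R$ is at most $1+\nm v$. Combine this with \eqref{PP}.
\end{proof}

\begin{lemma}\label{cut}
Let $|u|>m\ge1$, and let $s$ and $p$ refer to $L(u)$. There are at most $2s(m)+3$ pairs of words $(v_i,r_i)$ such that
\[
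\nm u\lesssim\sum_i(1+\nm{v_i})\nm{r_i}.
\]
Each $v_i$ is empty or is the derived word of $u$ at a factor of length $m+1$. Each $r_i$ is a factor of $u$ occurring at least $|v_i|$ times, with $|r_i|\le\max(m,p(m))$ and $|v_i||r_i|\le|u|$.
\end{lemma}

\begin{proof}
Mark a position if the factor of length $m$ starting there is right-special or equals the last factor of length $m$ of $u$. A run of unmarked positions cannot see the same factor twice. If it did, the factors would cycle through unmarked ones until the end of $u$, whereas the last factor is marked. So each such run has length less than $p(m)$.

At every marked position except the last, one of at most $2s(m)+1$ words $w_i$ of length $m+1$ occurs. Each occurrence of $w_i$ is marked and determines the piece $r_i$ of $u$ up to the next marked position. Thus $P_u$ is the sum of the terms $Q_{u,w_i}P_{r_i}$ and the contributions of two end pieces, of lengths at most $p(m)$ and $m$. Apply Lemma~\ref{product}, and take $v_i$ empty for the end pieces.
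\end{proof}

\begin{proof}[Proof of Proposition~\ref{power}, given Proposition~\ref{qual}]
Apply Lemma~\ref{cut} with $m=\lfloor\sqrt n\rfloor$ to an acyclic word of length $n$ on $d$ letters. By Lemma~\ref{derived}, the $v_i$ are acyclic on at most $d$ letters. By Lemma~\ref{trivial}, both $\nm{v_i}$ and $\nm{r_i}$ are $O(n^{1/8})$. So a term with $|v_i|\le n^{1/4}$ or $|r_i|\le n^{1/4}$ is $O(n^{3/16})$. Hence, for some $C_1=C_1(d)$,
\[
\nm u\le C_1n^{3/16}+C_1\max\{E_d(N)E_d(\ell):\ N,\ell\ge n^{1/4},\ N\ell\le n\}.
\]
Put $K=1/(2C_1)$. Choose $n_0$ so that, for $n\ge n_0$, both $E_d(n)\le\frac K2n^{1/4}$ and $C_1n^{3/16}\le\frac K2n^{7/32}$. Then choose $\gamma\in(7/32,1/4)$ so that $E_d(n)\le Kn^\gamma$ for $n_0\le n\le n_0^4$. The displayed inequality extends this bound to all larger $n$ by induction.
\end{proof}

\section{Substitutive structure of a counterexample}\label{limit}

Proposition~\ref{qual} holds for $d=1$, by the geometric series estimate in Lemma~\ref{trivial}. Suppose that it fails. Let $d\ge2$ be the least value for which it fails, and fix $\A$ with $d$ letters. In this section we extract a stationary sequence of substitutions from this failure.

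Call a subshift \textbf{full} if it is minimal, dendric and uses every letter of $\A$. Call a probability measure $\rho$ on $\T^\A$ \textbf{admissible} if $\int\zeta(u)\,d\rho=0$ for every nonempty word $u$. Admissibility is preserved by weak limits and by the maps $\zeta\mapsto\zeta\circ\tau$. It implies
\begin{equation}\label{parseval}
\int\|P_u\|^2\,d\rho=|u|,\qquad\int\|M_\tau\|^2\,d\rho=|\tau|.
\end{equation}
We topologize languages, and hence subshifts, as points of $\{0,1\}^{\A^*}$.

Let $\X$ be a compact family of full subshifts. Let $\mathcal T$ be a finite set of substitutions on $\A$ that are automorphisms of the free group and have positive incidence matrices. Let $\Omega$ be the compact space of sequences $\omega=(\tau_k,Z_k)_{k\in\Z}$ in $\mathcal T\times\X$ such that each $Z_k$ is the set of shifts of points of $\tau_k(Z_{k+1})$. Write $S$ for the shift on $\Omega$, and define a homeomorphism of $\Omega\times\T^\A$ by
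\[
g(\omega,\zeta)=(S\omega,\zeta\circ\tau_0).
\]
Write $g^k(\omega,\zeta)=(S^k\omega,\zeta_k)$, $\tau_{[j,k)}=\tau_j\circ\cdots\circ\tau_{k-1}$ and $M_{j,k}=M_{\tau_{[j,k)}}(\zeta_j)$. By \eqref{chain}, $M_{j,l}=M_{k,l}M_{j,k}$.

\begin{proposition}\label{stationary}
There are $\X$ and $\mathcal T$ as above, a $g$-invariant probability measure $\mathfrak m$, and $c>0$ such that:
\begin{itemize}
\item almost every conditional measure $\rho_\omega$ of $\mathfrak m$ on $\T^\A$ is admissible;
\item $\int\|M_{0,n}\|\,|\tau_{[0,n)}|^{-1/2}\,d\mathfrak m\ge c$ for every $n\ge1$.
\end{itemize}
\end{proposition}

For $\delta>0$, let $\X_\delta$ be the set of limits of languages $L(u_n)$, where the $u_n$ are acyclic words on $\A$ with $|u_n|\to\infty$ and $\nm{u_n}\ge\delta|u_n|^{1/4}$. This set is compact, and by assumption it is nonempty for some $\delta$.

\begin{lemma}\label{full}
Every member of $\X_\delta$ is the language of a full subshift.
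\end{lemma}

\begin{proof}
Call an acyclic subshift on $\A$ \emph{small} if $s(m)\le d-2$ for some $m\ge1$. Lemmas~\ref{derived} and~\ref{cut}, applied with this $m$, show that its words satisfy $\nm r\lesssim1+E_{d-1}(|r|)=o(|r|^{1/4})$. An acyclic subshift that is not small is dendric and has the largest possible complexity $(d-1)n+1$. In particular, a proper subshift of an acyclic subshift is small.

Let $L=\lim L(u_n)\in\X_\delta$. Along a subsequence, the word frequencies of $u_n$ converge to an invariant measure. Let $Y$ be its support, so that $L(Y)\subset L$. If $Y$ is minimal and not small, then it is full, and comparing complexities gives $L=L(Y)$. We rule out the other cases.

Each $w\in L(Y)$ has finitely many return words. By Poincar\'e recurrence and full support, $w$ occurs with uniformly bounded gaps in every point of $Y$ that contains it. These points therefore form a clopen invariant set. So if $Y$ is not minimal, it is the union of two small subshifts. In both remaining cases, then, $\nm r=o(|r|^{1/4})$ for $r\in L(Y)$.

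Apply Lemma~\ref{cut} to $u_n$ with $m$ fixed. A term with $r_i\notin L(Y)$ has $|v_i|=o(|u_n|)$, and so is $o(|u_n|^{1/4})$. Bounding the other terms by Lemma~\ref{trivial} gives
\[
\delta\lesssim m^{-1/4}\max\{\nm r:\ r\in L(Y),\ |r|\le dm\}.
\]
The right side tends to zero as $m\to\infty$, a contradiction.
\end{proof}

\begin{lemma}\label{carry}
There is $\delta'\in(0,\delta]$ such that, for every $Z\in\X_\delta$ and every nonempty $w\in L(Z)$, some return word $r$ to $w$ has $Z_{rw}\in\X_{\delta'}$.
\end{lemma}

\begin{proof}
Let $u_n$ be words witnessing $Z\in\X_\delta$. Cutting $u_n$ at the occurrences of $w$ gives $P_{u_n}=\sum_rQ_{u_n,rw}P_r+O(1)$, where $r$ runs over the $d$ return words. Every return word to $rw$ begins with $r$. Let $v_{n,r}$ be the derived word of $u_n$ at $rw$. Lemmas~\ref{trivial} and~\ref{product} give
\[
\delta|u_n|^{1/4}\le C\sum_r\nm{v_{n,r}}\,|r|^{1/4}+O(1),\qquad|v_{n,r}||r|\le|u_n|,
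\]
with $C\ge1$ absolute. So some $r$ has $\nm{v_{n,r}}\ge\frac{\delta}{2Cd}|v_{n,r}|^{1/4}$ for infinitely many $n$. These words are acyclic, and their languages converge to $L(Z_{rw})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stationary}]
Fix $Z\in\X_\delta$ and put $\X=\X_{\delta'}$. This is a compact family of infinite minimal subshifts. So for each $\ell$ there is $R(\ell)$ such that, in every member, each word of length $R(\ell)$ contains all words of length $\ell$. Compactness also gives $m\ge R(1)$ such that no word of length $m$ in any member has a period less than $R(1)$. Return words to words of length $m$ then contain every letter.

We construct words $w_k\in L(Z)$ with $Z_k:=Z_{w_k}\in\X$ and with return words $\tau_{[0,k)}(a)$. Start with $w_0$ empty and $Z_0=Z$. Given $w_k$, take $y\in L(Z_k)$ of length $m$. Occurrences of $y$ in $Z_k$ correspond to occurrences of $\tau_{[0,k)}(y)w_k$ in $Z$. Apply Lemma~\ref{carry} to the latter word and to the original subshift $Z$, so that $\delta'$ does not change. We obtain a return word $r$ to $y$ such that
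\[
w_{k+1}=\tau_{[0,k)}(ry)w_k\qquad\text{satisfies}\qquad Z_{k+1}=(Z_k)_{ry}\in\X.
\]
Let $\tau_k$ list the return words to $ry$. They have bounded length and contain every letter, and $\tau_k$ is an automorphism by Theorem~\ref{return}. So the $\tau_k$ lie in a finite set $\mathcal T$ of the required kind. Positivity gives $|\tau_{[0,k)}(a)|\asymp|\tau_{[0,j)}|\,|\tau_{[j,k)}|$, uniformly in $a$, $j$ and $k$.

Let $u_n$ witness $Z\in\X_\delta$, and choose $\chi_n,h_n$ nearly attaining $\nm{u_n}$. Let $\rho_n$ be the law of $\chi_ne(th_n)$ when $t$ has density $\frac12\big(\frac{\sin(\pi t/2)}{\pi t/2}\big)^2$. This density is positive on $[0,1]$ and has Fourier support $[-\frac12,\frac12]$. Hence $\rho_n$ is admissible and $\int\|P_{u_n}\|^{1/2}\,d\rho_n\gtrsim|u_n|^{1/4}$.

Fix $0\le j<k$. Apart from two bounded end pieces, $u_n=\tau_{[0,k)}(v_n)$ for some word $v_n$. By \eqref{chain}, \eqref{parseval} and H\"older's inequality,
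\[
|u_n|^{1/4}\lesssim|v_n|^{1/4}\Big(\int\|M_{j,k}\|\,d\rho_n\Big)^{1/2}|\tau_{[0,j)}|^{1/4}+O(1).
\]
So a weak limit $\rho$ of the $\rho_n$ satisfies $\int\|M_{j,k}\|\,d\rho\ge c\,|\tau_{[j,k)}|^{1/2}$, with $c>0$ independent of $j$ and $k$.

Extend $(\tau_k,Z_k)_{k\ge0}$ arbitrarily to a point $\omega_0\in(\mathcal T\times\X)^\Z$. Let $\mathfrak m$ be a weak limit of $\frac1N\sum_{k<N}g^k_*(\delta_{\omega_0}\times\rho)$. It is invariant, is carried by $\Omega\times\T^\A$, and satisfies the lower bound. Finally, $\int F(\omega)\zeta(u)\,d\mathfrak m=0$ for continuous $F$ and nonempty $u$, so its conditional measures are admissible.
\end{proof}

\section{Band-limited functions on a torus}\label{type}

In this section $\K$ is a coset of a subtorus of $\T^\A$, with its Haar probability measure. We fix $h,\xi\in\R^\A$ such that both $e(\R h)$ and $e(\R\xi)$ are dense in the subtorus. Both translation flows on $\K$ are then ergodic.

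A measurable function $F$ on $\K$ has \textbf{$h$-type at most $B$} if, for almost every $\zeta$, the function $t\mapsto F(\zeta e(th))$ agrees almost everywhere with a function of polynomial growth whose Fourier transform is supported in $[-B,B]$. That function extends to an entire function $F(\zeta,t)$ of exponential type at most $2\pi B$. We define $\xi$-type in the same way. A bounded function has $\xi$-type at most $B$ exactly when its Fourier series involves only characters $\zeta^v$ with $|v\cdot\xi|\le B$.

The type of a product is at most the sum of the types. By ergodicity, a function of finite type vanishes almost everywhere or almost nowhere. Applying this to minors shows that a family of vector-valued functions of finite $h$-type spans a measurable field of subspaces of constant dimension, and that finitely many members form a basis of this field almost everywhere.

The goal of the section is the following proposition, in which $a\cdot b=\sum_ia_ib_i$.

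\begin{proposition}\label{hartogs}
For each $r$ there is $C_r$ with the following property. Let $a,b:\K\to\C^r$ satisfy $a\cdot b=0$, where $a$ has finite $h$-type and $b$ has $\xi$-type at most $B>0$. Then $a$ lies almost everywhere in the span of bounded functions $a'$ that have finite $h$-type, have $\xi$-type at most $C_rB$, and satisfy $a'\cdot b=0$.
\end{proposition}

The interpolation step in the proof resembles the bivariate testing argument of Polishchuk and Spielman \cite{PS}, with von Neumann dimension in place of ordinary dimension; compare also \cite{El}. We first record two facts for use in Section~\ref{noflat}.

\begin{lemma}\label{closed}
Let $F_n$ be trigonometric polynomials of $h$-type at most $B$, bounded in $L^1(\K)$ and converging almost everywhere to $F$. Then $F$ has $h$-type at most $B$. The same holds for $\xi$.
\end{lemma}

\begin{proof}
By Fatou's lemma, for almost every $\zeta$ the integrals $\int|F_n(\zeta,t)|(1+t^2)^{-1}dt$ are bounded along a subsequence. Convolution with a fixed Schwartz function reproduces each $F_n(\zeta,\cdot)$, so $|F_n(\zeta,t)|\lesssim1+t^2$ along that subsequence. It therefore converges in the sense of tempered distributions.
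\end{proof}

\begin{lemma}\label{zeros}
Let $\mathcal Z_\zeta\subset\C$ be a measurable family of discrete multisets with $\mathcal Z_{\zeta e(th)}=\mathcal Z_\zeta-t$. Suppose that $\mathcal Z_\zeta$ is contained in the zero multiset of $F(\zeta,\cdot)$, where $F\ne0$ has $h$-type at most $B$. Then the mean number of points of $\mathcal Z_\zeta$ with real part in $[0,1)$ is $O(B)$. The same holds for $\xi$.
\end{lemma}

\begin{proof}
By Jensen's formula there are at most $O(BT)+o(T)$ zeros of modulus at most $T$. Apply the ergodic theorem to the points in a horizontal strip, and let the strip widen.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hartogs}]
We may assume $a\ne0$ almost everywhere. We first find one nonzero solution $a'$.

Choose $\gamma,\eta>0$, depending only on $r$, with $r(2\gamma)^2>r-1$ and $\gamma+\eta<1/2$. Multiply $\xi$ by $\eta/B$, and $h$ by a small constant, so that both given types are at most $\eta$. For $x=(t,s)\in\R^2$ write $x\zeta=\zeta e(th+s\xi)$.

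Let $W$ be the space of $G\in L^2(\R^2,\C^r)$ with Fourier support in $[-\gamma,\gamma]^2$. Restriction to $\Z^2$ embeds $W$ isometrically in $\ell^2(\Z^2,\C^r)$. Let $W'_\zeta$ be the space of square-summable sequences with $G(n)\in\C\,a(n\zeta)$ for all $n$. The projections onto $W$ and $W'_\zeta$ belong to the finite von Neumann algebra of $\Z^2$-equivariant measurable families of operators, with trace
\[
\operatorname{Tr}\Pi=\int\sum_{i=1}^r\langle\Pi_\zeta\delta_{0,i},\delta_{0,i}\rangle\,d\zeta.
\]
Their traces are $r(2\gamma)^2$ and $1$, and the identity has trace $r$. By the formula $\operatorname{Tr}(\Pi\wedge\Pi')+\operatorname{Tr}(\Pi\vee\Pi')=\operatorname{Tr}\Pi+\operatorname{Tr}\Pi'$, their intersection has positive trace. So for a set of $\zeta$ of positive measure there is a nonzero $G\in W\cap W'_\zeta$.

Take a typical such $\zeta$. For each integer $n$, the function $t\mapsto G(t,n)\wedge a((t,n)\zeta)$ is entire of exponential type less than $\pi$ and vanishes on $\Z$. By Carlson's theorem it is zero. Since $a\cdot b=0$, it follows that
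\[
G(t,n)\cdot b((t,n)\zeta)=0\qquad\text{for all }n\in\Z\text{ and almost all }t.
\]
Carlson's theorem in the second variable now gives $G(x)\cdot b(x\zeta)=0$ for almost all $x\in\R^2$.

Let $V_\zeta\subset W$ be the closed space of all solutions of this last equation. It depends measurably on $\zeta$, being the kernel of the bounded quadratic form $\int|G(x)\cdot b(x\zeta)|^2(1+\|b(x\zeta)\|^2)^{-1}dx$. For an orthonormal basis $(G_j)$ of $V_\zeta$, put $Q(\zeta)=\sum_jG_j(0)G_j(0)^*$. This matrix does not depend on the basis. It is bounded because evaluation at zero is bounded on $W$. By equivariance,
\[
Q(x\zeta)=\sum_jG_j(x)G_j(x)^*.
\]
So $Q$ has both types at most $2\gamma$, is not almost everywhere zero, and satisfies $b^{\mathsf T}Q=0$. A nonzero column of $Q$ is a solution $a'$. Its $\xi$-type in the original normalization is at most $B/\eta$.

If $r=1$, this finishes the proof. Otherwise, reorder the coordinates so that $a'_r\ne0$ almost everywhere. The function $\tilde a=a'_ra-a_ra'$ has finite $h$-type, has last coordinate zero, and satisfies $\tilde a\cdot b=0$. By induction on $r$ it lies in the required span, and hence so does $a=(\tilde a+a_ra')/a'_r$.
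\end{proof}

\section{Invariant subspaces of the cocycle}\label{noflat}

We now show that the measure $\mathfrak m$ of Proposition~\ref{stationary} cannot exist. This will prove Proposition~\ref{qual}. Implied constants in this section are independent of the level $k$.

\subsection{An expanding and a contracting direction}

Let $A_k$ be the incidence matrix of $\tau_k$. The cones $A_{-1}\cdots A_{-j}\R_{\ge0}^\A$ shrink to the ray through a positive probability vector $h=h(\omega)$. Define $h_k$ for $k\in\Z$ by $h_0=h$ and $h_{k+1}=A_kh_k$, and put $\theta_k=\|h_k\|_1$. Then
\[
h_k=\theta_kh(S^k\omega),\qquad(h_k)_a\asymp\theta_k,\qquad\theta_{k+1}\ge2\theta_k,\qquad\theta_k/\theta_j\asymp|\tau_{[j,k)}|.
\]
Let $\mathfrak k(\omega)$ be the smallest rational subspace containing $h$. The subtorus $K(\omega)=e(\mathfrak k)$ is the closure of $e(\R h)$.

\begin{lemma}\label{directions}
For almost every $\omega$, the measure $\rho_\omega$ is invariant under $K(\omega)$. Moreover, there is $\xi\in\mathfrak k$ with $e(\R\xi)$ dense in $K(\omega)$ such that $\xi_k=A_{k-1}\cdots A_0\xi$ tends to zero exponentially.
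\end{lemma}

\begin{proof}
If $v\in\Z^\A$ and $v\cdot h>0$, then $v^{\mathsf T}A_{-1}\cdots A_{-j}$ is positive for large $j$. Thus $\zeta^v=\zeta_{-j}(u)$ for a nonempty word $u$. Admissibility of $\rho_{S^{-j}\omega}$ gives $\int\zeta^v\,d\rho_\omega=0$. By conjugation the same holds when $v\cdot h<0$. This proves the invariance.

Apply the Oseledets theorem to the cocycle $(A_k)$, which takes values in $GL_d(\Z)$. On any equivariant field of rational subspaces, the Lyapunov exponents sum to zero. Indeed, the determinant there is a ratio of lattice covolumes, and by Poincar\'e recurrence this ratio equals one infinitely often.

The field $\mathfrak k$ is equivariant. Let $\mathfrak s\subset\mathfrak k$ be the subspace with negative exponents, and let $\mathfrak k'$ be the smallest rational subspace containing $\mathfrak s$. The exponents on $\mathfrak k/\mathfrak k'$ are nonnegative and sum to zero, so they all vanish. Since $h_{-j}$ decays exponentially, $h$ must lie in $\mathfrak k'$. Hence $\mathfrak k'=\mathfrak k$. We can therefore choose $\xi\in\mathfrak s$ outside the countably many proper rational subspaces of $\mathfrak k$.
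\end{proof}

Put $\varepsilon_k=\sum_{j\ge k}\|\xi_j\|$, so that $\varepsilon_k\to0$. Apart from bounded end pieces, a word of $Z_k$ is the image under $\tau_k$ of a shorter word of $Z_{k+1}$. Iterating gives
\begin{equation}\label{bounded}
|\xi_k(v)|\lesssim\varepsilon_k\qquad\text{for all }v\in L(Z_k).
\end{equation}

\subsection{Two invariant forms}

\begin{lemma}\label{forms}
There exist $\omega$ as in Lemma~\ref{directions}, a coset $\K$ of $K(\omega)$, a constant $\psi>0$, and matrix-valued functions $\kappa$ and $H_k$ $(k\ge0)$ on $\K$, such that:
\begin{itemize}
\item $\kappa$ is integrable and has finite $h$-type;
\item $\int\|H_k\|\lesssim1$, and $H_k$ has $\xi$-type $O(\varepsilon_k)$;
\item $M_{0,k}^*H_kM_{0,k}=\theta_kH_0$ and $\tr(\kappa H_0)=\psi$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\Omega\times\T^\A$ define positive semidefinite matrices
\[
\kappa^{(j)}=\theta_{-j}M_{-j,0}M_{-j,0}^*,\qquad H^{(l)}=\theta_l^{-1}M_{0,l}^*M_{0,l}.
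\]
Haar measure on any coset of $K(\omega)$ is admissible at every level, since each $h_k$ is positive. By \eqref{parseval}, these matrices are uniformly bounded in $L^1$ of every coset, and hence in $L^1(\mathfrak m)$. Also $\tr(\kappa^{(j)}H^{(l)})=(\theta_{-j}/\theta_l)\|M_{-j,l}\|^2$, so Proposition~\ref{stationary} gives
\begin{equation}\label{lower}
\int\big(\tr\kappa^{(j)}H^{(l)}\big)^{1/2}\,d\mathfrak m\gtrsim1.
\end{equation}

Koml\'os's theorem \cite{Ko} says that an $L^1$-bounded sequence has a subsequence whose arithmetic means converge almost everywhere to an integrable function. Apply it to the sequences $\frac1n\sum_{j\le n}\kappa^{(j)}$ and $\frac1n\sum_{l\le n}H^{(l)}$. We obtain convex combinations $\kappa'_n\to\kappa$ and $H'_n\to H$. With $M=M_{0,1}$ we have
\[
\kappa^{(j+1)}\circ g=\theta_1^{-1}M\kappa^{(j)}M^*,\qquad H^{(l+1)}=\theta_1^{-1}M^*(H^{(l)}\circ g)M.
\]
The averages satisfy the corresponding fixed point equations up to errors tending to zero in $L^1$. So $\kappa$ and $H$ satisfy them exactly, and $\psi=\tr(\kappa H)$ is $g$-invariant.

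By concavity, \eqref{lower} holds for the pair $\kappa'_n,H'_m$. Let $n\to\infty$ and then $m\to\infty$. At each step the integrands are uniformly integrable, by the Cauchy--Schwarz inequality and the bound $\tr(YY')\le\tr Y\tr Y'$ for positive semidefinite matrices. Hence $\int\psi^{1/2}\,d\mathfrak m>0$.

Next we use the Hopf argument. Put $\psi'=\min(\psi,1)$ and
\[
O(\omega,\delta)=\sup_{|t|\le\delta}\int|\psi'(\omega,\zeta e(th))-\psi'(\omega,\zeta)|\,d\rho_\omega.
\]
This tends to zero with $\delta$, since the flow preserves $\rho_\omega$. Invariance of $\psi$ gives $O(\omega,1)\le O(S^{-j}\omega,2^{-j})$. Integrating in $\omega$ and letting $j\to\infty$ shows that $O(\omega,1)=0$. So $\psi$ is constant on almost every coset.

Choose a typical $\omega$ and a typical coset $\K$ on which this constant is positive, and put $H_k=H\circ g^k$. The matrices $\kappa^{(j)}$ have $h$-type at most $1$. By \eqref{bounded}, the matrices $H^{(l)}\circ g^k$ have $\xi$-type $O(\varepsilon_k)$. Lemma~\ref{closed} and Fatou's lemma complete the proof.
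\end{proof}

From now on $\omega$ and $\K$ are fixed. We write $M_k(\zeta)=M_{\tau_{[0,k)}}(\zeta)$ and $\zeta_k=\zeta\circ\tau_{[0,k)}$ also for complex $\zeta$.

\subsection{The cocycle inside the polydisc}

Inside the polydisc, asymptotic pairs of points diagonalize the cocycle. This is where we use that the extension graphs are connected.

For a right-infinite word $x$, the series $P_x(\zeta)$ converges when all $|\zeta_a|<1$, and it satisfies \eqref{chain}. A \textbf{fork} of a subshift $Z$ is a pair $(x,x')$ of right-infinite words with $x_0\ne x'_0$ such that $y.x$ and $y.x'$ belong to $Z$ for some left-infinite word $y$.

\begin{lemma}\label{forks}
A full subshift has finitely many forks, and the graph on $\A$ whose edges are their pairs of initial letters is connected.
\end{lemma}

\begin{proof}
At most $d-1$ left-infinite words can be followed by two different letters. None of them ends at two different positions of one point, since the subshift has no periodic points. So a continuation of such a word branches at most $d-1$ times, and there are finitely many forks.

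Let $\Gamma_n$ join $a$ to $b$ if some word $w$ of length $n$ can be followed by both. The graph $\Gamma_0$ is complete. The path in $E(w)$ between the right vertices $a$ and $b$ connects them in $\Gamma_{n+1}$. So all the $\Gamma_n$ are connected. They decrease, and by compactness their intersection is the graph in the statement.
\end{proof}

\begin{lemma}\label{diagonal}
There are matrices $\Delta,\Delta_k$ of power series converging in the open polydisc, and diagonal matrices $D_k$ of monomials of degree $O(\theta_k)$, such that
\begin{equation}\label{diag}
\Delta_k(\zeta_k)M_k(\zeta)=D_k(\zeta)\Delta(\zeta)
\end{equation}
for infinitely many $k$, which may be taken from any prescribed infinite set. Moreover:
\begin{itemize}
\item for some $r_0>0$, $\Delta_k(z)$ and its inverse are uniformly bounded on $\|z\|_\infty\le r_0$;
\item every monomial in $\Delta_k(z)$ is $z(v)$ for some $v\in L(Z_k)$;
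\item $\Delta(\zeta)$ is invertible whenever $0<|\zeta_a|<1$ for all $a$.
\end{itemize}
\end{lemma}

\begin{proof}
By compactness there are right halves $x^{(k)}$ of points of $Z_k$ with $\tau_k(x^{(k+1)})=x^{(k)}$. Choose $d-1$ forks of $Z_k$ whose initial letters form a spanning tree. Let the rows of $\Delta_k$ be the corresponding differences $P_x-P_{x'}$, together with $P_{x^{(k)}}$. Then $\Delta_k(0)$ is one of finitely many invertible matrices, and $\Delta_k(z)-\Delta_k(0)=O(\|z\|_\infty)$ uniformly near zero. This gives the first two properties.

Since $M_k$ is invertible, $\tau_{[0,k)}$ maps each chosen fork to two distinct words. They have the form $uy,uy'$, where $(y,y')$ is a fork of $Z_0$. The corresponding row of $\Delta_k(\zeta_k)M_k$ is $\zeta(u)(P_y-P_{y'})$, and the last row is $P_{x^{(0)}}$. As $Z_0$ has finitely many forks, we get \eqref{diag} with one matrix $\Delta$ for infinitely many $k$.

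Comparing orders of vanishing at zero shows that $\deg\det D_k\le\deg\det M_k\lesssim\theta_k$. For the last property, apply \eqref{diag} with $k$ so large that $\|\zeta_k\|_\infty\le r_0$.
\end{proof}

Define an operator on $d\times d$ matrices by
\[
\M_k(\zeta)Y=M_k(\zeta)\,Y\,M_k(\zeta^{-1})^{\mathsf T}.
\]
On the torus this is $M_kYM_k^*$. If $\tilde\tau$ is the mirror image of $\tau$, then
\[
M_\tau(\zeta^{-1})=\operatorname{diag}(\zeta\circ\tau)^{-1}M_{\tilde\tau}(\zeta)\operatorname{diag}(\zeta).
\]
Apply Lemma~\ref{diagonal} to the mirror images of the $\tau_k$ and $Z_k$, and multiply the resulting $\Delta_k(z)$ and $\Delta(z)$ on the right by $\operatorname{diag}(z)$. This gives an identity of the form \eqref{diag} for $M_k(\zeta^{-1})$.

Fix an infinite set $\mathcal I$ of levels on which both identities hold. Taking tensor products and $m$th exterior powers, and writing $\mathbf M_k=\bigwedge^m\M_k$, we get
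\begin{equation}\label{bigdiag}
\boldsymbol\Delta_k(\zeta_k)\,\mathbf M_k(\zeta)=\mathbf D_k(\zeta)\,\boldsymbol\Delta(\zeta)\qquad(k\in\mathcal I).
\end{equation}
Evaluate these matrices at $\zeta e(iyh)$, with $\zeta\in\K$ and $y>0$. Then $\boldsymbol\Delta$ is invertible. By \eqref{bounded}, $\boldsymbol\Delta_k$ is a bounded function of $\zeta$ of $\xi$-type $O(\varepsilon_k)$. Finally, there is a constant $y_0$ such that
\begin{equation}\label{window}
\boldsymbol\Delta_k^{\pm1}\text{ and }\mathbf D_k^{\pm1}\text{ are uniformly bounded for }y_0\le y\theta_k\le2y_0.
\end{equation}

\subsection{Analytic subspaces do not grow}

For a field $\mathcal N$ of spaces of matrices over $\K$, let $J_k(\mathcal N)$ be the factor by which $\M_k$ multiplies volume on $\mathcal N$. If $p$ is the exterior product of a basis of $\mathcal N$, this is $\|\mathbf M_kp\|/\|p\|$. For $\mathcal N=0$ it is one.

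\begin{proposition}\label{nogrowth}
Suppose that for every large $k$ the field $\M_k\mathcal N$ is spanned by bounded functions of finite $h$-type and of $\xi$-type $O(\varepsilon_k)$. Then $\int_\K\log J_k(\mathcal N)$ is bounded for $k\in\mathcal I$.
\end{proposition}

\begin{proof}
Let $m=\dim\mathcal N\ge1$. Let $p_k$ be the exterior product of a basis of $\M_k\mathcal N$ chosen among the given functions. Since $\M_k^{-1}$ has Laurent polynomial entries, $\mathcal N$ itself has a basis of bounded functions of finite $h$-type. Let $p$ be their exterior product. Then $\mathbf M_kp$ is parallel to $p_k$, and this persists for their entire extensions along $h$.

For $\operatorname{Im}t>0$ put $\varphi(\zeta,t)=\boldsymbol\Delta(\zeta e(th))\,p(\zeta,t)$. By ergodicity there is an index $J$ such that $\varphi_J(\zeta,\cdot)\not\equiv0$ for almost every $\zeta$. Put $R=\varphi/\varphi_J$.

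\emph{Step 1: each nonzero coordinate of $R$ satisfies $|R_I(\zeta,t)|=c_I\exp(-b_I\operatorname{Im}t)$, with constants $c_I$ and $b_I$.}

Fix $y>0$. By \eqref{bigdiag}, for large $k\in\mathcal I$ the function $R_I(\cdot,iy)$ is a constant times a character times
\[
(\boldsymbol\Delta_kp_k)_I\big/(\boldsymbol\Delta_kp_k)_J,
\]
evaluated at $t=iy$. The function $p_k(\cdot,iy)$ is the convolution of $p_k$ along $h$ with a Schwartz function. So the numerator and the denominator are bounded and have $\xi$-type $O(\varepsilon_k)$.

Thus $s\mapsto R_I(\zeta e(s\xi),iy)$ extends meromorphically. By Lemma~\ref{zeros}, its zeros and poles have mean density $O(\varepsilon_k)$ for arbitrarily large $k$. So almost surely it has none. By Hadamard's factorization theorem it has the form $\exp(\alpha+\beta s)$, and Poincar\'e recurrence forces $\operatorname{Re}\beta=0$. Hence $|R_I(\cdot,iy)|$ is invariant under the $\xi$-flow, and so is constant.

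Use this for all rational $y$. For almost every $\zeta$, the meromorphic function $R_I(\zeta,\cdot)$ has modulus depending only on $\operatorname{Im}t$. It therefore has no zeros or poles, and the harmonic function $\log|R_I|$ is affine in $\operatorname{Im}t$. This proves Step 1.

\emph{Step 2: passage to the real axis.}

Put $q_0=p/\varphi_J=\boldsymbol\Delta^{-1}R$. For $k\in\mathcal I$ put $q_k=\mathbf M_kq_0=\boldsymbol\Delta_k^{-1}\mathbf D_kR$. By Step 1, these functions are holomorphic for $\operatorname{Im}t>0$, and their norms are bounded above and below when $\operatorname{Im}t$ stays in a compact subset of $(0,\infty)$. Define
\[
G_k(y)=\int_\K\log\|q_k(\zeta,iy)\|\,d\zeta\qquad(y>0).
\]
Up to an additive constant, $\log\|q_k\|$ is the average of $\log|\ell(q_k)|$ over unit linear forms $\ell$. Take Laplacians in $t$ and average over $\zeta$. This shows that $G_k$ is convex, and that the total mass of $G_k''$ is $2\pi$ times the mean number of zeros of $\ell(q_k)$ with real part in $[0,1)$.

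Those zeros are zeros of $\varphi_J\,\ell(q_k)=\ell(\mathbf M_kp)$, which has $h$-type $O(\theta_k)$. By Lemma~\ref{zeros}, $G_k'$ has total variation $O(\theta_k)$ on $(0,\infty)$. In particular $G_0(0+)$ is finite.

By Step 1 and $R_J=1$, we have $\|R\|\asymp1$ for $0<y\le2y_0$. So \eqref{window} gives $G_k=O(1)$ on $[y_0/\theta_k,2y_0/\theta_k]$. Hence $G_k'=O(\theta_k)$ somewhere in this interval, and therefore everywhere. It follows that $G_k(0+)=O(1)$. Finally, bounded convergence gives
\[
\int\log J_k(\mathcal N)=\lim_{y\to0}\int\log\frac{\|\mathbf M_kp\|}{\|p\|}(\zeta,iy)\,d\zeta=G_k(0+)-G_0(0+)=O(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{qual}]
Assume that it fails, and keep the objects constructed above. For a large constant $C_*$, let $\mathcal S_k$ be the family of pairs $(Y,\lambda)$ of bounded functions on $\K$, with $Y$ matrix-valued and $\lambda$ scalar, such that:
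\begin{itemize}
\item $Y$ and $\lambda$ have finite $h$-type;
\item $\M_kY$ and $\lambda$ have $\xi$-type at most $C_*\varepsilon_k$;
\item $\tr(YH_0)=\psi\lambda$.
\end{itemize}
The operator $\M_k\M_{k+1}^{-1}$ is one of finitely many Laurent polynomials in $\zeta_k$, so its $\xi$-type is $O(\|\xi_k\|)$. Since $\varepsilon_k=\varepsilon_{k+1}+\|\xi_k\|$, we have $\mathcal S_{k+1}\subset\mathcal S_k$ when $C_*$ is large. The fields spanned by the $\mathcal S_k$ therefore stabilize to a field $\mathcal S$.

By Lemma~\ref{forms},
\begin{equation}\label{pairing}
\tr\big((\M_kY)H_k\big)=\theta_k\tr(YH_0).
\end{equation}
Apply Proposition~\ref{hartogs} to $a=(\theta_k^{-1}\M_k\kappa,1)$ and $b=(H_k^{\mathsf T},-\psi)$. When $C_*$ is large, it shows that $(\kappa,1)$ lies in the span of $\mathcal S_k$ for every $k$. Hence $(\kappa,1)\in\mathcal S$.

Let $\mathcal N$ be the image of $\mathcal S$ under $(Y,\lambda)\mapsto Y$, and let $\mathcal N_0=\{Y\in\mathcal N:\tr(YH_0)=0\}$. Then $\mathcal N=\mathcal N_0\oplus\C\kappa$. For large $k$, the field $\mathcal N_0$ is spanned by the functions $\lambda'Y-\lambda Y'$ with $(Y,\lambda),(Y',\lambda')\in\mathcal S_k$. So Proposition~\ref{nogrowth} applies to both $\mathcal N$ and $\mathcal N_0$.

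On the other hand, \eqref{pairing} gives
\[
\frac{J_k(\mathcal N)}{J_k(\mathcal N_0)}=\frac{\dist(\M_k\kappa,\M_k\mathcal N_0)}{\dist(\kappa,\mathcal N_0)}\ge\frac{\theta_k\psi}{\|H_k\|\,\|\kappa\|}.
\]
By Jensen's inequality, the integral of the logarithm of this ratio is at least $\log\theta_k-O(1)$. This tends to infinity, contradicting Proposition~\ref{nogrowth}.
\end{proof}

Proposition~\ref{power} and Theorem~\ref{D} are now proved.

\section{Spectral measures}\label{spec}

It remains to pass from words to spectra. Periodic points contribute only countably many eigenvalues, so we assume that $\mu$ has no atoms. After a higher block recoding, a locally constant roof has the form $x\mapsto h_{x_0}$, and a given long cylinder is the cylinder of a letter. Such a recoding shifts word lengths by a constant and preserves the extension graphs of long words. By rescaling time we may assume $h_a\ge1$ for all $a$.

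Let $U_t=e(t\Lambda)$ be the Koopman group of the suspension flow, for the measure $\mu\times dt$. Fix $\phi\in L^2[0,1)$ of norm one, and put $F_w(x,t)=1_{[w]}(x)\phi(t)$. As $w$ ranges over long words and $\phi$ over a basis, the translates of these functions span a dense subspace. For the transformation itself, take $h_a=1$ and $F_w=1_{[w]}$. Everything below then applies with the circle in place of the line.

\begin{lemma}\label{towers}
Let $a$ be a letter and $m\ge1$. There are at most $2s(m)$ words $w_i$ of length $m+1$, and words $r_i\in L(X)$ of length at most $p(m)$, such that
\[
F_a=\sum_i\pi_i(\Lambda)F_{w_i},\qquad\text{where }\pi_i(\lambda)=Q_{r_i,a}(e(-\lambda h)).
\]
Let $q_i$ be the least period of $w_i$, and let $t_i$ be the value of $h$ on its prefix of length $q_i$. Then $\|F_{w_i}\|^2\le1/q_i$. If $q_i\le m/2$, then also $\|F_{w_i}-U_{-t_i}F_{w_i}\|^2\le4/m$.
\end{lemma}

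\begin{proof}
Cut each point at the starting positions of right-special words of length $m$. As in Lemma~\ref{cut}, a gap longer than $p(m)$ makes the point eventually periodic, and such points have measure zero. The word $w_i$ of length $m+1$ at a cut determines the piece $r_i$ up to the next cut. This gives the identity.

Return times to $[w_i]$ are at least $q_i$, so $\mu[w_i]\le1/q_i$. If $q_i\le m/2$, then points of $[w_i]\setminus\sigma^{-q_i}[w_i]$ have return time greater than $m/2$. Hence $\mu([w_i]\,\triangle\,\sigma^{q_i}[w_i])\le4/m$.
\end{proof}

\subsection{The dimension bound}

\begin{proof}[Proof of Theorem~\ref{A}]
After recoding by sufficiently long blocks, every nonempty word has an acyclic extension graph and $s(m)\le d-1$ for all $m\ge1$. It suffices to treat the spectral measure $\nu$ of $F_a$, for a letter $a$, on an interval $I$ of length one.

Let $c$ be the exponent in Proposition~\ref{power}, and put $\delta=c/2$. Apply Lemma~\ref{towers} with $m$ large. By Lemma~\ref{derived}, the derived word of $r_i$ at $a$ is acyclic on at most $d$ letters. So $\nm{Q_{r_i,a}}\lesssim m^{1/4-c}$.

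Let $B_m$ be the set of $\lambda\in I$ such that, for some $i$, either
\[
|\pi_i(\lambda)|>m^{1/2-2\delta},\qquad\text{or}\qquad q_i\le m^{1-\delta}\ \text{ and }\ |1-e(t_i\lambda)|<m^{-\delta}.
\]
By \eqref{PP} with $R\asymp m$, the first condition holds only on $O(m^{1-c+\delta})=O(m^{1-\delta})$ intervals of length $1/m$. The second holds on $O(q_i)$ intervals of length $O(m^{-\delta}/q_i)$, and $m^{-\delta}/q_i\ge1/m$. So $B_m$ is covered by $O(m^{1-\delta})$ intervals of length $1/m$.

By Lemma~\ref{towers}, the spectral projection of $F_{w_i}$ to $I\setminus B_m$ has norm $O(m^{\delta-1/2})$. Here we use the first bound of that lemma if $q_i>m^{1-\delta}$, and the second otherwise. Therefore
\[
\nu(I\setminus B_m)^{1/2}\lesssim m^{1/2-2\delta}\,m^{\delta-1/2}=m^{-\delta}.
\]
By the Borel--Cantelli lemma, $\nu|_I$ is carried by $\bigcup_j\bigcap_{k\ge j}B_{2^k}$. Each of these intersections has upper box dimension at most $1-\delta$. Take $c_d=\delta$.
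\end{proof}

\begin{proof}[Proof of Corollary~\ref{B}]
Let $T$ be an exchange of $d$ intervals. Discard its periodic points, which contribute only eigenvalues. The invariant measure is then nonatomic. Code orbits by the $d$ intervals. This coding is injective, since an interval on which all iterates of $T$ are isometries consists of periodic points. Let $X$ be the support of the image measure.

The points whose code begins with $w$ form an interval $I_w$. The sets $TI_{aw}$ and the sets $I_{wb}$ are two partitions of $I_w$ into intervals, and edges of $E(w)$ correspond to overlaps of positive measure. Suppose there were a cycle, and take an interval in it with leftmost right endpoint. It overlaps two disjoint intervals of the cycle, and the left one of these ends sooner, which is a contradiction. So $X$ is acyclic on $d$ letters, and Theorem~\ref{A} applies.

A translation flow decomposes into periodic cylinders and minimal components. Each minimal component is a suspension over an exchange of at most $4g$ intervals, with a roof that is constant on each interval. Apply Theorem~\ref{A} to its coding.
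\end{proof}

\subsection{General subshifts of linear complexity}

\begin{proof}[Proof of Theorem~\ref{C}]
We may take $D$ to be an integer. Let $c$ be the exponent of Proposition~\ref{power} for $2D+1$ letters. Implied constants in this proof depend only on $D$. Suppose that for infinitely many $n$, no word with length in $[n,Ln]$ has a cycle in its extension graph. We show that the spectrum is singular if $L$ is large.

These hypotheses survive higher block recoding, so it suffices to treat $1_{[a]}$ for a letter $a$. For all large $n$, the interval $[n,2n]$ contains an integer $m$ with $s(m)\le2D$. Put
\[
\gamma=\limsup_{u\in L(X),\ |u|\to\infty}\nm u\,|u|^{-1/4},
\]
which is finite by Lemma~\ref{trivial}. We first show that $\gamma=0$. Fix $\gamma'>\gamma$, so that $\nm r\le\gamma'|r|^{1/4}+O_{X,\gamma'}(1)$ on $L(X)$.

Take a large $n$ for which $[n,Ln]$ is free of cycles, and $m\in[n,2n]$ with $s(m)\le2D$. Apply Lemma~\ref{cut} to a word $u\in L(X)$ with $m<|u|\le Ln$. By Lemma~\ref{derived}, applied to $L(u)$, the $v_i$ are acyclic on at most $2D+1$ letters. Also $|v_i|^{1/4-c}|r_i|^{1/4}\le(Ln)^{1/4-c}(2Dn)^c$. Proposition~\ref{power} therefore gives
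\[
\nm u\lesssim\gamma'L^{-c}(Ln)^{1/4}+o(n^{1/4}).
\]
The same bound is immediate for $|u|\le m$.

Next choose $m'\asymp Ln$ with $s(m')\le2D$ and $\max(m',p(m'))\le Ln$. Apply Lemmas~\ref{cut} and~\ref{trivial}, with $m'$ in place of $m$, to an arbitrarily long word $u\in L(X)$. They give
\[
\nm u\lesssim(|u|/m')^{1/4}\max\{\nm r:\ r\in L(X),\ |r|\le Ln\}.
\]
Combine the two bounds, let $n\to\infty$, and then let $\gamma'\to\gamma$. We get $\gamma\lesssim L^{-c}\gamma$. So $\gamma=0$ once $L$ is large in terms of $D$.

Finally, apply Lemma~\ref{towers} along a sequence $m\to\infty$ with $s(m)\le2D$. Let $\varrho_w$ be the density of the absolutely continuous part of the spectral measure of $1_{[w]}$. Then
\[
\varrho_a^{1/2}\le\sum_i\big(m^{-1/2}|\pi_i|\big)\,(m\varrho_{w_i})^{1/2}.
\]
There are at most $4D$ terms. Since $\gamma=0$, each $m^{-1/2}\pi_i$ tends to zero in Lebesgue measure. By Lemma~\ref{towers}, either $m\varrho_{w_i}$ or $m|1-e(q_i\lambda)|^2\varrho_{w_i}$ has integral at most $4$. So $m\varrho_{w_i}$ is bounded in measure, uniformly in $m$. Hence $\varrho_a=0$.
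\end{proof}

\end{document}
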